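# Prime factors and the projective hierarchy

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Among measure-preserving transformations, primeness and simplicity are complete co-analytic properties, so neither is Borel. This answers a question of Glasner and King.

Two neighboring properties lie higher. "$T$ has a prime factor" is $\mathbf\Sigma^1_2$-complete, and "every factor of $T$ has a prime factor" is $\mathbf\Pi^1_3$-complete. In consequence, there is an explicit weak-mixing transformation which has the latter property if and only if every real number is constructible.

## §1 INTRODUCTION

Since Halmos and Rohlin, a dynamical property has been studied as a subset of the Polish space of transformations. The Zero-One Law of Glasner and King [GK] says that such a subset is meager or residual, provided that it is Baire-measurable. How complicated can a natural property be?

Glasner and King took *primeness* as a test case. They showed it to be co-analytic, and asked whether it, or the related property of *simplicity*, is Borel. Much of what they left open has since been settled. Every countable group has their weak Rohlin property [GTW], and the generic transformation is neither prime [Ag1] nor simple [Ag2]. To our knowledge, the Borel question has remained open.

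Some non-Borel properties are known. Measure-distality is complete co-analytic [BF], and isomorphism of ergodic transformations is complete analytic [FRW]. The transformations used there come with many factors, so they do not bear on primeness. Both results concern the first level of the projective hierarchy, and we know of no classical property of transformations that has been placed higher. We answer both halves of the Borel question, and show that prime factors lead to the second and third levels.

*Miscellany.* Let $\mathbb A$ be the space of invertible measure-preserving transformations of a non-atomic Lebesgue probability space, with the coarse topology. A ***factor*** is a *non-trivial* invariant sigma-algebra, possibly the whole one. It is ***prime*** if it includes no other factor.

An ergodic $T$ is ***2-fold simple*** if each ergodic 2-fold self-joining is product measure or lives on the graph of an invertible map. It is ***simple*** if, in addition, each ergodic pairwise-independent self-joining of finite order is product measure; see [dJR].

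Put $\mathcal N:=\mathbb N^{\mathbb N}$. A set is ***complete*** for a pointclass if it belongs to the class, and each subset of $\mathcal N$ in the class is a continuous preimage of it. For the projective classes, see [Kec].

COMPLEXITY THEOREM, 1. *In $\mathbb A$:*

(a) *"$T$ is prime" is $\mathbf\Pi^1_1$-complete.*

(b) *"$T$ has a prime factor" is $\mathbf\Sigma^1_2$-complete.*

(c) *"Every factor of $T$ has a prime factor" is $\mathbf\Pi^1_3$-complete.*

(d) *"$T$ is simple" and "$T$ is 2-fold simple" are $\mathbf\Pi^1_1$-complete.*

*All the reductions take weak-mixing values. In* (d), *the values have rank one.*

The upper bounds are routine, and are left to the Appendix. The lower bounds show that the measurability of natural dynamical properties can depend on the axioms of set theory.

COROLLARY 2. (i) *There is an explicit weak-mixing $T$ for which the statement "every factor of $T$ has a prime factor" holds iff every real is constructible. If ZFC is consistent, it does not decide this statement.*

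(ii) *If $V=L$, there is a continuous family $(T_p)_{p\in\{0,1\}^{\mathbb N}}$ such that $\{p\mid T_p\text{ has a prime factor}\}$ is neither Baire- nor Lebesgue-measurable.*

Glasner and King also suggested that the answer might vary with the acting group $\Gamma$. It does. The Appendix shows, for countable $\Gamma$:

(3) *If the abelianization of $\Gamma$ is not a torsion group, then* (1a,b,c) *hold for $\Gamma$-actions. If $\Gamma$ is an abelian torsion group, then the set of prime actions is empty.*

**Chains of words.** Parts (a,b,c) come from a single construction. A ***word*** is a tuple $y=(y_1,\dots,y_m)\in\mathcal N^m$ with $m\ge1$. An ***array*** is an $m\times n$ matrix of natural numbers, with $m\ge1$ and $n\ge0$; the empty arrays $\varnothing_m$ are regarded as distinct. The truncation $y|n$ is the array formed by the first $n$ terms of each $y_j$.

For a set $\tau$ of arrays, let $P(\tau)$ comprise the words all of whose truncations lie in $\tau$. A ***chain*** is a *finite*, possibly empty, subset of $P(\tau)$ which is linearly ordered by "is a prefix of". It is ***maximal*** if no other chain includes it. The sets $\tau$ form a Cantor space.

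REALIZATION THEOREM, 4. *There is a continuous map $\tau\mapsto T_\tau\in\mathbb A$, with weak-mixing values, such that:*

- *$T_\tau$ is prime iff $P(\tau)$ is empty.*
- *$T_\tau$ has a prime factor iff some chain is maximal.*
- *Every factor of $T_\tau$ has a prime factor iff every chain lies in a maximal chain.*

PROOF OF (1a,b,c). Suppose that $P_p$, for $p\in\mathcal N$, are sets of words, and that "$y\in P_p$" is a closed relation for each length of word. Let $\tau_p$ comprise the arrays $y|n$ with $y\in P_{p'}$ for some $p'$ agreeing with $p$ in the first $n$ places. Then $p\mapsto\tau_p$ is continuous and $P(\tau_p)=P_p$. Using only words of length one yields (a).

Now fix a closed $W\subset\mathcal N^4$. Say that $\alpha$ *answers* $\gamma$ if no $\beta$ has $(p,\gamma,\alpha,\beta)\in W$. Identify $\mathcal N$ with $\mathcal N^3$, and write $y_j=(\gamma_j,\alpha_j,\beta_j)$. Let $P_p$ comprise the words with
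$$\gamma_1=\dots=\gamma_m\quad\text{and}\quad(p,\gamma_1,\alpha_j,\beta_{j+1})\in W\ \text{ for all }j<m.$$
This set is closed under prefixes and contains all words of length one. A word has no proper extension in $P_p$ exactly when $\alpha_m$ answers $\gamma_1$. The maximal chains are the sets of prefixes of such words.

So a maximal chain exists iff *some* $\gamma$ has an answer. Every chain lies in a maximal one iff *each* $\gamma$ has an answer, because a word which can be extended at all can be extended with $\alpha_{m+1}$ arbitrary. As $W$ varies, these two conditions on $p$ define all $\mathbf\Sigma^1_2$ sets and all $\mathbf\Pi^1_3$ sets. ◆

PROOF OF COROLLARY 2. We use two facts from [Je, Chap. 25]. First, the set of constructible reals is lightface $\Sigma^1_2$. It is therefore the set of those $\gamma$ which have an answer, for a closed $W$ given by a recursive tree and not involving $p$. This tree specifies $\tau$, and $T_\tau$ fulfills (i). The statement holds in $L$ and fails after adding a Cohen real.

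Second, if $V=L$ then some $\mathbf\Sigma^1_2$ set is neither Baire- nor Lebesgue-measurable. Apply (1b) to it. ◆

*Question.* Does (1a) hold for every finitely generated infinite group?

## §2 PRESCRIBING THE PRIME FACTORS

Veech [Ve] showed that the factors of a simple map correspond to compact subgroups of its centralizer. This was used in [GW] and [dJ] to produce maps with non-unique prime factors, and with none. Parreau and Roy [PR] obtained prime maps as Poisson suspensions. We combine these ideas with that of [FRW], where branches of a tree become involutions. The new ingredient is an infinite-measure transformation whose centralizer has prescribed finite subgroups.

Suppose $S$ preserves a sigma-finite measure $\mu$ on a standard Borel space $X$. An ***$S$-kernel*** is a measurable family of probability measures $Q(x,\cdot)$ on $X$ such that $Q(Sx,\cdot)=S_*Q(x,\cdot)$ a.e., and $\int Q(x,\cdot)\,d\mu\le\mathrm{const}\cdot\mu$. It defines a bounded operator on $L^2(\mu)$, also called $Q$.

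**Overview of the proof.** We construct $(S:X,\mu)$, with $\mu$ infinite and non-atomic, and a group $\mathbb D$ acting freely on $X$, on the right, by Borel maps commuting with $S$. Call a subgroup $K\subset\mathbb D$ ***good*** if it is finite and preserves $\mu$. Let $Q_K(x,\cdot)$ be the uniform measure on $xK$. We will arrange the following.

(5a) *$S$ is ergodic, and a sequence of its powers tends weakly to $\frac12 Id$ on $L^2(\mu)$.*

(5b) *Each idempotent $S$-kernel equals $Q_K$ for some good $K$.*

(5c) *There is an inclusion-preserving map $K\mapsto C(K)$ from good groups to chains, with $C(\{1\})=\varnothing$ and $|K|\le2^{|C(K)|}$. For each chain $C\supset C(K)$, some good $K'\supset K$ has $C(K')=C$ and $|K'|=2^{|C|}$.*

The transformation $T=T_\tau$ will be the Poisson suspension of $S$.

### The Poisson suspension

Let $\omega$ be a Poisson process on $X$ with intensity $\mu$, and let $T$ move each of its points by $S$. Write $N(A)$ for the number of points in $A$. We use these standard facts; see [LP].

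The $L^2$-space of $\omega$ is the orthogonal sum of the chaoses $H_n$, $n\ge0$, and $T$ acts on $H_n$ as the $n^{\text{th}}$ symmetric tensor power of $S$. The compensated integral $I$ is an isometry of $L^2(\mu)$ onto $H_1$, with $I(\mathbf 1_A)=N(A)-\mu(A)$. For $\Phi\in H_n$ with $n\ge1$, the difference $\nabla_x\Phi:=\Phi(\omega+\delta_x)-\Phi(\omega)$ lies in $H_{n-1}$ for a.e. $x$, and $\int\|\nabla_x\Phi\|^2\,d\mu=n\|\Phi\|^2$.

For good $K$, let $\mathcal F_K$ be the factor generated by the $N(A)$, where $A$ is $K$-invariant and of finite measure. The next argument is that of [PR]; its positivity step is from [LPR].

LEMMA 6. *Assume* (5a,b). *Then $T$ is weak-mixing, and each factor of $T$ includes some $\mathcal F_K$. Moreover, $\mathcal F_{K'}\subset\mathcal F_K$ iff $K'\supset K$.*

PROOF. By (5a), the operator which multiplies $H_n$ by $2^{-n}$ is a weak limit of powers of $T$. So $T$ is weak-mixing, and each bounded operator commuting with $T$ preserves every $H_n$.

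Let $E$ be conditional expectation on a factor $\mathcal F$. Then $EI(h)=I(Qh)$, where $Q$ is an orthogonal projection commuting with $S$.

*$Q$ is not zero.* There is a non-zero real $\mathcal F$-measurable $\Phi$ in some $H_n$, $n\ge1$. Mecke's formula, together with $\Phi\perp\nabla_x\Phi$, gives
$$\mathbb E[\Phi^2N(A)]=\int_A\|\Phi+\nabla_x\Phi\|^2\,d\mu=\mu(A)\|\Phi\|^2+\int_A\|\nabla_x\Phi\|^2\,d\mu .$$
If $Q=0$, then $EN(A)=\mu(A)$. So the last integral vanishes for all $A$ of finite measure, and $\Phi=0$.

*$Q$ is an $S$-kernel.* Put $h:=Q\mathbf 1_A$. Since $EN(A)\ge0$, we have $I(h)\ge-\mu(A)$. Conditioning on the points in a set $B$ of finite measure gives $I(h\mathbf 1_B)\ge-\mu(A)$. A non-null $B\subset\{h<-\varepsilon\}$ may hold arbitrarily many points, so $h\ge0$. Any $B$ may hold no points, so $\int h\le\mu(A)$.

Thus the self-adjoint $Q$ is given by a sub-probability kernel which carries $\mu$ to a measure $\le\mu$. Its total mass is $S$-invariant, hence constant. As $Q^2=Q\ne0$, the constant is $1$.

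Now (5b) gives $Q=Q_K$. Hence $EN(A)=N(A)$ for $K$-invariant $A$, and so $\mathcal F\supset\mathcal F_K$.

Finally, $\omega$ is a Poisson process on $X/K$ whose points have been lifted independently and uniformly. So the conditional expectation of $I(h)$ on $\mathcal F_K$ is $I(Q_Kh)$. If $\mathcal F_{K'}\subset\mathcal F_K$, then each $K'$-invariant $h$ is therefore $K$-invariant, and freeness forces $K\subset K'$. The converse is clear. ◆

### Switches and counters

The ***switches*** are the arrays, together with one extra symbol $*$. Let $\mathbb B$ be the compact group of maps from switches to $\mathbb Z/2$, and let $e_i$ be the indicator of switch $i$. We introduce countably many ***rules*** $c$, each with a set $I_c$ of switches. There are three families of ***checks***:

- For each array $\sigma$: the set consisting of $\sigma$ and its one-column extensions.
- The set $\{*,\varnothing_1,\varnothing_2,\dots\}$.
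- For each array $\sigma$: the set $\{\sigma\}$ if $\sigma\notin\tau$, and the empty set otherwise.

There is also one ***conflict*** $\{i,j\}$ for each pair of arrays which differ at an entry that both possess.

**The group of a rule.** Let $F_c:=(\mathbb Z/2)^{I_c}\times\mathbb Z$. Its last coordinate is the ***counter***. We equip $F_c$ with commuting left and right actions of a countable group $D_c$.

For a check, $D_c$ is the abelian group on generators $r$ and $a_i$, $i\in I_c$, with relations $a_i^2=r$. Reading $b_i$ as the integer $0$ or $1$, both actions are given by
$$r(b,q):=(b,q+1),\qquad a_i(b,q):=(b+e_i,\;q+b_i).$$

For a conflict, $D_c$ is the infinite dihedral group $\langle a_i,a_j\mid a_i^2,a_j^2\rangle$, and $r:=(a_ia_j)^2$. Identify $(b_i,b_j,q)$ with $r^qa_i^{b_i}a_j^{b_j}$, and let $D_c$ act by left and right multiplication.

In both cases $a_i\mapsto e_i$ defines a homomorphism of $D_c$ onto $\bigoplus_{I_c}\mathbb Z/2$, with infinite cyclic kernel $\langle r\rangle$. The right action is free. Two points lie in one orbit iff their switches differ in finitely many places. A generator, acting on either side, changes $|q|$ by at most $1$.

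**The fiber.** A point of $F$ is a pair $f=(b,q)$, where $b\in\mathbb B$ and $q$ assigns an integer $q_c$ to each rule. It has a component $f_c\in F_c$ for every $c$.

Let $r_c$ be the map which adds $1$ to $q_c$. Let $u_i$ act by $a_i$, on the left, on every component whose rule involves $i$. These maps generate a countable group $G$. Each $\langle r_c\rangle$ is normal in $G$. Since two switches share at most one conflict, the quotient of $G$ by all the $r_c$ is abelian.

Let $\mathbb D$ be the closed subgroup of $\prod_cD_c$ comprising those $d$ whose coordinates project to the restrictions of a single $\beta(d)\in\mathbb B$. It acts freely on $F$, on the right, commuting with $G$. Points $(b,q)$ and $(b',q')$ lie in one $\mathbb D$-orbit iff the support of $b+b'$ meets each check in a finite set.

**The measure.** Number the rules $c=1,2,\dots$, and call $f$ ***tame*** if $|q_c|\le2^c$ for all large $c$. Give each value of $q_c$ the mass $1/(2^{c+1}+1)$, and give $\mathbb B$ its Haar probability. The product measures on the sets
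$$F^{(n)}:=\{f\mid |q_c|\le2^c\text{ for all }c>n\}$$
are consistent. They define a sigma-finite measure $m$ living on the tame points.

Consider a Borel bijection $\theta$ of $F$ which translates $b$ by a constant, and permutes each counter in a manner depending only on $b$. It preserves measure on $F^{(n)}\cap\theta^{-1}F^{(n)}$. Consequently:

(7) *If $\theta$ and $\theta^{-1}$ carry a.e. point to a tame point, then $\theta$ preserves $m$.*

By Borel–Cantelli, $2^c-|q_c|\to\infty$ a.e. So bounded changes of the $|q_c|$ are harmless, and $G$ preserves $m$. By Kolmogorov's zero-one law, a function invariant under all $r_c$ depends only on $b$. If it is also invariant under all $u_i$, it is constant. Thus $G$ acts ergodically.

LEMMA 8. *Every compact subgroup of $\mathbb D$ is finite, and* (5c) *holds.*

PROOF. We first describe the finite subgroups of each $D_c$. They meet $\langle r\rangle$ trivially.

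For a check, the homomorphism to $\mathbb Z$ given by $a_i\mapsto1$, $r\mapsto2$ kills torsion. So a torsion element flips an even number of switches. Conversely, each even finite set $J\subset I_c$ has the unique torsion lift $r^{-|J|/2}\prod_{i\in J}a_i$, and this lifting is a homomorphism.

For a conflict, a non-trivial finite subgroup has order two, and flips just one of the two switches.

Let $K$ be compact, so that each projection $K_c$ is finite. Then $\beta$ is injective on $K$. The union of the supports of the $\beta(d)$, $d\in K$, includes no conflict and meets each check finitely.

Fix $d\in K$, and say that a switch is *on* if $\beta(d)$ is $1$ there. Distinct arrays of one size conflict. By the first family of checks, then, an array is on iff one of its one-column extensions is on. So for each $m$, either no $m$-rowed array is on, or exactly the truncations of one word are. By the third family, that word belongs to $P(\tau)$. By the second check, only finitely many words occur. Having no conflicts, they form a chain $C$.

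Thus $\beta(d)=\beta_C$, where $\beta_C$ turns on the truncations of the words in $C$, and turns on $*$ iff $|C|$ is odd. The union of these chains, over $d\in K$, is likewise finite and free of conflicts. Call it $C(K)$. Then $|K|\le2^{|C(K)|}$.

Now let $K$ be good and let $C\supset C(K)$ be a chain. The set $U:=\{\beta_{C'}\mid C'\subset C\}$ is a group of order $2^{|C|}$. We lift it homomorphically to $\mathbb D$, one rule at a time.

At a check, use the unique torsion lift. At a conflict, $U$ flips at most one of the two switches. If it flips neither, use the identity. If it flips $i$, send those $\beta$ with $\beta_i=1$ to the involution in $K_c$ when there is one, and to $a_i$ otherwise. Send the remaining $\beta$ to the identity. The resulting group $K'$ includes $K$.

For $d\in K'$, each coordinate $d_c$ either agrees with that of a member of $K$, or changes $|q_c|$ by at most $|C|+1$. Since $K$ is finite and preserves $m$, the point $fd$ is tame for a.e. $f$. By (7), $K'$ preserves $m$. Below, $\mu$ will be a product of $m$ with a measure that $\mathbb D$ does not touch, so preserving $m$ is the same as preserving $\mu$. ◆

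### The transformation $S$

The base is a variant of the Hajian–Kakutani map [HK]. Let $Z$ comprise the 3-adic integers $z=\sum z_n3^n$, other than ordinary integers, whose digits are eventually $0$ or $1$. Let $Z_0$ be the subset where all digits are $0$ or $1$; then $Z=Z_0+\mathbb Z$. Giving each digit the mass $\frac12$ defines, as above, a sigma-finite measure $\zeta$ with $\zeta(Z_0)=1$. Adding an integer alters finitely many digits, and preserves $\zeta$.

Fix a sequence $g_0,g_1,\dots$ which lists the identity, each $r_c$ and each $u_i$ infinitely often. Put $w_n(z):=g_n^{z_n}\cdots g_0^{z_0}$. On $(X,\mu):=(Z\times F,\zeta\times m)$, define
$$S^k(z,f):=\big(z+k,\;w_n(z+k)^{-1}w_n(z)f\big),$$
where $n$ is any index beyond which the digits of $z$ and $z+k$ agree. The group $\mathbb D$ acts on the second coordinate.

LEMMA 9. *Suppose that a bounded measurable field $(Q_z)_{z\in Z}$ of operators on $L^2(m)$ commutes with $S$. Then $Q_z$ is a.e. equal to a single operator, which commutes with $G$.*

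PROOF. Regard $G$ as a group of unitaries. By hypothesis, $w_n(z)Q_zw_n(z)^{-1}$ does not depend on $z_0,\dots,z_n$. Its average $R_n$ over $Z_0$ therefore satisfies $R_{n-1}=\frac12(R_n+g_n^{-1}R_ng_n)$.

Fix vectors $v,v'$, and put $\psi_n(h):=\langle R_nhv,hv'\rangle$ for $h\in G$. These functions are uniformly bounded, and
$$\psi_k(h)=\int_{Z_0}\psi_n\big(g_n^{z_n}\cdots g_{k+1}^{z_{k+1}}\,h\big)\,d\zeta .$$

Let $g=r_c$, and condition on the digits at those places which do not list $g$. Since conjugation carries $g$ to $g^{\pm1}$, the argument of $\psi_n$ becomes $wg^{\sum\pm z_j}h$, with $w$ and the signs fixed. The exponent has a translated binomial law, whose variation distance from its shift by $1$ tends to zero as $n\to\infty$. Hence $\psi_k(gh)=\psi_k(h)$.

So the $\psi_k$ descend to an abelian quotient of $G$, where the same argument applies to $g=u_i$. Thus they are all one constant. Consequently the $R_n$ equal a single $R$, which commutes with $G$.

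On $Z_0$, the conditional expectation of $Q_z$ given $z_0,\dots,z_n$ is $w_n^{-1}Rw_n=R$. Martingale convergence gives $Q_z=R$ on $Z_0$, hence on $Z$. ◆

PROOF OF (5a). Apply Lemma 9 to multiplication by a bounded invariant function. Since $G$ is ergodic, so is $S$.

If $g_n$ is the identity and $z_n\in\{0,1\}$, then $S^{3^n}(z,f)=(z+3^n,f)$. Consider finite-measure rectangles whose base prescribes the first few digits and confines the others to $\{0,1\}$. For two such, $\mu(S^{3^n}A\cap A')=\frac12\mu(A\cap A')$ once this $n$ is large. Their indicators span a dense subspace. ◆

LEMMA 10. *For each $S$-kernel $Q$ and a.e. $x$, the measure $Q(x,\cdot)$ lives on $\{S^kx\cdot d\mid k\in\mathbb Z,\ d\in\mathbb D\}$.*

PROOF. Let $x'=(z',f')$ have law $Q(x,\cdot)$, where $x=(z,f)$.

*The base.* The law of the 3-adic integer $z'-z$ is an $S$-invariant function of $x$. So it is a constant $\eta$. For $\eta$-a.e. $\theta$, then, $z+\theta\in Z$ for a.e. $z$.

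Each 3-adic integer has a unique expansion with digits $-1,0,1$, and the finite expansions give the ordinary integers. If both $z$ and $z+\theta+k$ lie in $Z_0$, then each non-zero digit of $\theta+k$ determines the corresponding digit of $z$. For $\theta\notin\mathbb Z$ this confines $z$ to a nullset, whatever the integer $k$. Thus $\eta$ lives on $\mathbb Z$.

Conditioning on $z'-z=k$ and applying $S^{-k}$, we may assume that $z'=z$. By Lemma 9, $Q$ now comes from a $G$-equivariant probability kernel on $F$.

*The fiber.* The sum $\beta:=b+b'$ is unchanged when $G$ acts on both $f$ and $f'$. So its law does not depend on $f$. Fix a check $c$. We must show that $J:=I_c\cap\operatorname{supp}\beta$ is a.s. finite.

For real $t$, let $\varphi_t(f,\beta)$ be the conditional expectation of $\exp(\mathrm it(q'_c-q_c))$, given $f$ and $\beta$. Each $r_{c'}$ preserves $q'_c-q_c$. So for a.e. $\beta$, the function $\varphi_t(\cdot,\beta)$ depends only on $b$. For $i\in J$, the map $u_i$ changes $q'_c-q_c$ by $b'_i-b_i=\pm1$. Hence
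$$\|\varphi_t(\cdot+e_i,\beta)-\varphi_t(\cdot,\beta)\|=|e^{\mathrm it}-1|\cdot\|\varphi_t(\cdot,\beta)\|\qquad\text{in }L^2(\mathbb B).$$
If $J$ is infinite, the left side tends to zero along $J$, since $e_i\to0$ in $\mathbb B$. Then $\varphi_{1/n}(\cdot,\beta)=0$ for all $n\geq1$. But $\varphi_{1/n}\to1$. ◆

PROOF OF (5b). By Lemma 10 and freeness, $x'=S^kx\cdot d$ for a unique $(k,d)\in\mathbb Z\times\mathbb D$. The law of $(k,d)$ is an $S$-invariant function of $x$, hence a constant $\rho$. As $Q^2=Q$, we have $\rho*\rho=\rho$.

An idempotent probability on a countable group is uniform on a finite subgroup. Apply this to the projections of $\rho$ on the groups $\mathbb Z\times D_1\times\dots\times D_n$. We find that $\rho$ is Haar measure on a compact subgroup $K$, which necessarily lies in $\mathbb D$. By Lemma 8, $K$ is finite.

Each $d\in K$ now carries $\mu$ to an $S$-invariant measure $\le\mathrm{const}\cdot\mu$, hence to a multiple of $\mu$. Having finite order, $d$ preserves $\mu$. ◆

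**Final step.** By Lemma 6, the prime factors of $T$ are exactly the $\mathcal F_K$ with $K$ a maximal good group. The same lemma shows that every factor has a prime factor iff every $\mathcal F_K$ does.

By (5c), a good $K$ lies in a maximal good group iff $C(K)$ lies in a maximal chain. Also, every chain is some $C(K)$, and $\{1\}$ is maximal iff $P(\tau)$ is empty. These are the three equivalences of the Realization Theorem.

The space $(X,\mu)$ does not depend on $\tau$, and each generator of $G$ depends on at most one coordinate of $\tau$. So if $\tau_k\to\tau$, then $S_{\tau_k}x=S_\tau x$ eventually, for each $x$. By Scheffé's lemma the operators on $L^2(\mu)$ converge strongly, and so do their tensor powers. Thus $T_{\tau_k}\to T_\tau$. ◆

## §3 SIMPLICITY

Poisson suspensions have too many joinings to be simple, so (1d) needs another construction. We alternate Ornstein's random spacers [Or] with stages resembling Katok's map. The non-graph joining will be a limit of off-diagonals, as in [CE]. Notation starts afresh.

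The well-founded trees on $\mathbb N$ form a complete co-analytic set [Kec, §27]. So (1d) follows from the next result.

PROPOSITION 11. *There is a continuous map from trees $\tau$ on $\mathbb N$ to weak-mixing rank-one transformations $(T,\mu)$, such that $T$ is simple if $\tau$ is well-founded, and is not 2-fold simple otherwise.*

**The stacks.** List the finite sequences of natural numbers as $\sigma_0,\sigma_1,\dots$, each after its parent. Let $n^-$ index the parent of $\sigma_n$, and call $n$ a *child* of $n^-$. Put $r_n:=2^{\operatorname{length}(\sigma_n)}\le2^n$. Fix increasing integers $M_l\geq1$ with
$$2\big(1-\tfrac1{2r+1}\big)^{M_l}\le4^{-l}\qquad\text{for }1\le r\le2^{l+1}.$$
Stack $n$ has height $h_n$, with $h_0=1$. Put $s_n:=\lceil\sqrt{h_n}\,\rceil$. We pass to stack $n+1$ in two moves, filling unused levels with spacers.

*Scramble.* Cut stack $n$ into $p_n$ copies. In a ***scrambled stack*** of height $H_n:=p_n(h_n+s_n)$, start copy $k$ at level $k(h_n+s_n)+\xi_k$. Here $0\le k<p_n$ and $0\le\xi_k<s_n$. We take $p_n\ge(8^{n+1}M_nh_n)^2$, and choose the $\xi_k$, as the Appendix allows, so that:

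(12) *Whenever $0<|j|\le(1-2^{-n})p_n$, the empirical law of the pairs $(\xi_k,\xi_{k+j})$ is within variation distance $2^{-n}$ of uniform.*

*Bend.* Put $L_n:=H_n+r_nh_n$ and $h_{n+1}:=(2r_n+1)L_n$. Let $\delta_n:=L_{n^-}$ if $n>0$ and $\sigma_n\in\tau$, and $\delta_n:=0$ otherwise. Cut the scrambled stack into copies indexed by $|i|\le r_n$. Start copy $i$ at level $(i+r_n)L_n+|i|\delta_n$. The copies fit, since $\delta_n\le h_n$.

The proportions of spacers are summable, so the measure is finite. The heights do not depend on $\tau$, and each stack depends on finitely many of its coordinates. Hence $T$ varies continuously.

For all large $n$, a point $x$ has a level in stack $n$ and copy-numbers $k_n(x)$ and $i_n(x)$. These data determine $x$. By Borel–Cantelli, a.e. $x$ eventually has its level at least $2^{-n}h_n$ from both ends of the stack, and has $k_n(x)$ at least $2^{-n}p_n$ from both ends of its range.

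LEMMA 13. *If an ergodic self-joining $\lambda$ is not $\mu\times\mu$, then $\lambda$-a.s. $k_n(x)=k_n(y)$ for all large $n$.*

PROOF. Let $\varphi$ and $\psi$ be indicators of unions of levels of a fixed stack. Any $s_n$ consecutive levels of stack $n$ are covered, except for a proportion $o(1)$, by whole copies of stack $n-1$. Indeed, the gaps between these copies are shorter than $2s_{n-1}$, apart from at most one gap of length $O(r_{n-1}h_{n-1})=o(s_n)$. So the averages of $\varphi$ and $\psi$ over such windows tend uniformly to their integrals.

Call $(x,y)$ and $(T^tx,T^ty)$ *$n$-equivalent* if neither point leaves scrambled stack $n$ during the move, all four points lie in stack $n$, and the two pairs have the same value of $j:=k_n(y)-k_n(x)$. Other pairs form singleton classes. These finite equivalence relations increase to the orbit relation. By the reverse martingale theorem, the average of $\varphi\otimes\psi$ over the $n$-class of $(x,y)$ tends a.s. to $\int\varphi\otimes\psi\,d\lambda$.

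Suppose $n$ is large and $j\ne0$. The class consists, for each pair of copies $(k,k+j)$, of all level-pairs $(t,\;t+d+\xi_k-\xi_{k+j})$ in stack $n$, where $d$ is fixed. Since $x$ and $y$ avoid the ends, (12) applies to $j$. Moreover, the range of $t$ is, up to $O(s_n)$ values, a single interval of length at least $2^{-n}h_n$, and $s_n=o(2^{-n}h_n)$.

Averaging first over $k$ and then over $t$ gives $\int\varphi\,d\mu\int\psi\,d\mu+o(1)$. So if $j\ne0$ infinitely often with positive probability, then $\lambda=\mu\times\mu$. ◆

Eventual agreement of the $k_n$ is a nullset for $\mu\times\mu$. So a.e. ergodic component of $\mu\times\mu$ is $\mu\times\mu$ itself, and $T$ is weak-mixing.

When $x$ and $y$ both lie in stack $n$, let $D_n$ be the level of $y$ minus the level of $x$. Write $i_n:=i_n(x)$ and $j_n:=i_n(y)-i_n(x)$. If $k_n(x)=k_n(y)$, then
$$D_{n+1}=D_n+j_nL_n+v_n\delta_n,\qquad\text{where }v_n:=|i_n+j_n|-|i_n|. \tag{14}$$
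In this case $j_n$ is the integer nearest to $D_{n+1}/L_n$.

**A well-founded tree.** Fix an ergodic $\lambda\ne\mu\times\mu$. Let $E_N$ be the event that $x$ and $y$ lie in stack $N$ and have $k_n(x)=k_n(y)$ for all $n\ge N$. Then $\lambda(E_N)\to1$. Call $n\ge N$ *active* if $j_n\ne0$. For each $l$, we claim that
$$\lambda\big(E_N\cap\{l\text{ has at least }M\text{ active children}\}\big)\le2\big(1-\tfrac1{4r_l+1}\big)^M. \tag{15}$$

It suffices to count the children below some $m>N$. Condition on both points lying in scrambled stack $m$, at a given displacement $d$ with $|d|<h_m$. By invariance, the level of $x$ is then uniform on at least half of that stack. At the cost of a factor $2$, take it uniform on the whole.

Given that $x$ lies in stack $N$, the numbers $i_{m-1},\dots,i_N$ are now independent and uniform. Reveal them in this order, solving (14) downward from $D_m=d$ by the nearest-integer rule. Each $j_n$ is known before $i_n$ is revealed. On $E_N$ we must have $|i_n+j_n|\le r_n$. When $j_n\ne0$, this fails with probability at least $1/(2r_n+1)$. As $r_n=2r_l$ for children of $l$, (15) follows.

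Let $E'_N\subset E_N$ be the event that each $l$ has at most $M_{\max(l,N)}$ active children. By (15), $\lambda(E'_N)\to1$. On $E'_N$, the following sums have finitely many non-zero terms:
$$J_*:=D_N+\sum_{n^-<N\le n}v_n\delta_n,\qquad J_l:=j_l+\sum_{n^-=l,\ \sigma_n\in\tau}v_n\quad(l\ge N). \tag{16}$$
Let a superscript $m$ mean that the sums are restricted to $n<m$. Then (14) gives
$$D_m=J_*^m+\sum_{N\le l<m}J_l^mL_l .$$
Here $|J_*^m|\le(N+1)2^NM_Nh_N$ and $|J_l^m|\le2^{l+2}M_l$. So the terms preceding $J_l^mL_l$ total at most $(l+5)2^lM_lh_l<L_l/2$ in absolute value. Thus $D_m$ determines all the coefficients.

Two typical pairs on one $T\times T$-orbit have the same $D_m$ for all large $m$. If both lie in $E'_N$, they therefore have the same numbers (16). By ergodicity, *these numbers are a.e. constant on $E'_N$.*

Now (16) computes $j_l$ from $x$ and from the $j_n$ at the children of $l$ in $\tau$. Since $\tau$ is well-founded, induction shows that $x$ determines every $j_l$. It then determines $D_N$, and so $y$. As $\lambda(E'_N)\to1$, the joining lives on the graph of a map. By symmetry, the map is invertible. Thus $T$ is 2-fold simple.

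A well-founded tree omits arbitrarily long sequences. Along them $\delta_n=0$ and $r_n\to\infty$, so $T^{L_n}\to Id$. Being rigid, $T$ has singular spectrum. Host's theorem [Ho] says that the pairwise-independent self-joinings of a weak-mixing map with singular spectrum are product measures. So $T$ is simple.

**An infinite branch.** Let $n_0<n_1<\cdots$ index a branch of $\tau$, so that $r_{n_l}=2^l$. Let $A_l$ be the event that both points lie in stack $n_l+1$, with $D_{n_l+1}=\varepsilon_lL_{n_l}$ for a sign $\varepsilon_l$.

Suppose that $y=T^{L_{n_m}}x$, that $x$ lies in stack $n_k$, and that $0<|i_{n_l}|<2^l$ for $k\le l\le m$. A displacement of $\varepsilon L_{n_l}$ moves copy $i$ to copy $i+\varepsilon$, leaving the residual displacement $-\varepsilon\operatorname{sgn}(i)L_{n_{l-1}}$. Working downward, we see that $A_m,\dots,A_k$ all hold, with
$$\varepsilon_{l-1}=-\varepsilon_l\operatorname{sgn}(i_{n_l})\qquad(k<l\le m). \tag{17}$$

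Our assumptions on $x$ fail with a probability that tends to zero as $k\to\infty$, uniformly in $m$. Take a limit point of these off-diagonal joinings. Each event in question is a finite union of rectangles. So in the limit, $A_l$ and (17) hold a.s. for all large $l$. Let $\lambda$ be an ergodic component with the same property. It is not product measure, since $(\mu\times\mu)(A_l)\to0$.

Suppose that $\lambda$ lives on a graph. Fix $k$ so that, with probability above $0.9$, $A_k$ holds and both $A_l$ and (17) hold for all $l>k$. Extended by zero, $\varepsilon_k$ is a function of $x$. So for large $l$, with probability above $0.9$, $x$ lies in stack $n_l$ and $\varepsilon_k$ equals some function $\Psi$ of its level there. Thus
$$\Psi=\varepsilon_l\prod_{k<t\le l}\big(-\operatorname{sgn}(i_{n_t})\big)\ne0$$
with probability above $0.8$.

Condition on $A_l$, on $\varepsilon_l$, and on the level of $x$ in stack $n_l$. This fixes $\Psi$ and all factors but the last. By invariance, $i_{n_l}$ is uniform on its range with one endpoint removed. So the displayed equality has probability at most $\frac12$. This contradiction proves Proposition 11. ◆

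## §A APPENDIX

PROOF OF THE UPPER BOUNDS IN (1). Identify each non-trivial sigma-algebra with its conditional expectation $E$. In the strong operator topology, these form a Polish space. The relations "$E$ commutes with $T$" and "$E'\le E$, $E'\ne E$" are Borel. So "$E$ is a prime factor of $T$" is $\mathbf\Pi^1_1$, and counting quantifiers gives (a,b,c). This applies to any countable acting group.

For (d), the conditions that a self-joining be ergodic, a product, pairwise independent, or a graph are Borel. The last says that its Markov operator is unitary. Simplicity adds one universal quantifier over joinings. ◆

PROOF OF (3). Suppose that the abelianization of $\Gamma$ is not torsion. Pulling an action back along a quotient map does not alter its factors. So we may assume that $\Gamma$ is abelian and torsion-free, and fix a subgroup $\mathbb Z\subset\Gamma$.

Induce the map $S$ of §2 to an ergodic $\Gamma$-action on $(\Gamma\times X)/\mathbb Z$, a disjoint union of copies of $X$. The weak limit in (5a) persists. An equivariant kernel, started in $X$, lands in a given copy $\gamma X$ with constant probability. Conditioned on this and composed with $\gamma^{-1}$, it is an $S$-kernel. By Lemma 10, the kernel thus lives on the orbits of the free action of $\Gamma\times\mathbb D$.

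As $\Gamma$ is torsion-free, the compact subgroups of $\Gamma\times\mathbb D$ lie in $\mathbb D$. The proofs of (5b), Lemma 6 and the Final step now apply unchanged.

Next let $\Gamma$ be an abelian torsion group. For each $\gamma$, the $\gamma$-invariant sets form a $\Gamma$-invariant sigma-algebra. It is non-trivial, because the space is non-atomic. In a prime action, then, every $\gamma$ acts trivially. But the trivial action is not prime. ◆

PROOF OF (12). Choose the $\xi_k$ independently and uniformly. For fixed $j\ne0$, the number of occurrences of a given pair has mean $(p_n-|j|)/s_n^2$, and changes by at most $2$ when one $\xi_k$ is altered. By the bounded-differences inequality, it deviates from its mean by $\eta p_n$ with probability at most $2e^{-\eta^2p_n/2}$.

Take $\eta:=4^{-n}/s_n^2$. There are fewer than $2p_ns_n^2$ such events, so for large $p_n$ some choice avoids them all. ◆
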